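# Smooth local isometric embedding of surfaces: nonnegative curvature suffices, finite-order vanishing does not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth surface metric with Gauss curvature $K\ge0$ has a $C^\infty$ local isometric embedding in $\mathbb R^3$, with no condition on the zeros of $K$. We also construct a smooth metric whose curvature is $x^2+O(|z|^3)$ near the origin and which has no $C^7$ isometric immersion in $\mathbb R^3$ on any neighbourhood of the origin. Together these results determine which Taylor series of nonnegatively curved metrics guarantee local embeddability.

## 1. Introduction

Let $g$ be a smooth ($C^\infty$) metric near a point $o$ of a surface, with Gauss curvature $K$. Clelland, Ivey, Tehseen and Vassiliou [CITV] classify the metrics whose isometric embedding system can be integrated explicitly by Darboux's method. They assume $K\neq0$, so that the system has two distinct characteristics. In that case local solutions always exist. The underlying question, which goes back to Schläfli (1873) and appears in Yau's list [Y], is whether the system can be solved at all where $K=0$ and the characteristics merge.

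### Previous results

Analytic metrics embed locally, by the Janet–Cartan theorem. For smooth metrics the following is known; see also the book [HH].

* **Nonnegative curvature.** C.-S. Lin [L1] obtained a $C^s$ embedding for each finite $s$, on a neighbourhood that shrinks as $s\to\infty$. Hong and Zuily [HZ] obtained a $C^\infty$ embedding when $K\ge0$ vanishes to finite order. To my knowledge the general $C^\infty$ case has remained open.
* **Other signs.** Smooth or sufficiently smooth embeddings exist if $dK(o)\ne0$ [L2], or if $o$ is a nondegenerate critical point of $K$ [K2]. They also exist under various nondegeneracy hypotheses on $K$ and its zero set [HHL, H, K1, HK, Li].
* **Counterexamples.** Pogorelov [P] found a $C^{2,1}$ metric with no local $C^2$ embedding. The preprint [NY] of Nadirashvili and Yuan gives smooth examples whose curvature vanishes to infinite order. Khuri [K3] gave unsolvable Monge–Ampère equations, also infinitely degenerate. I further recall, but have not been able to confirm, a 2026 announcement by OpenAI of a smooth example with Euclidean Taylor series, built from negatively curved discs inside positively curved regions. No novelty is claimed here for infinitely degenerate examples.

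For comparison, Long [Lo] has recently shown that every smooth four-dimensional metric embeds locally in $\mathbb R^{10}$.

### New results

**Theorem A.** *If $g$ is smooth and $K\ge0$ near $o$, then a neighbourhood of $o$ has a $C^\infty$ isometric embedding in $\mathbb R^3$.*

**Theorem B.** *Let $g$ be smooth. Suppose there are points $z_j\to o$, $z_j\neq o$, and numbers $\epsilon_j$ that are $O(\operatorname{dist}(z_j,o)^N)$ for every $N$, such that*
$$|K|+|dK|\le\epsilon_j,\qquad \nabla^2K\ge-\epsilon_j\,g\qquad\text{at }z_j .$$
*Then there is a smooth metric with the same Taylor series as $g$ at $o$ for which no neighbourhood of $o$ has a $C^7$ isometric immersion in $\mathbb R^3$.*

Theorem B applies to $g=e^{-x^4/6}(dx^2+dy^2)$, where $K=x^2e^{x^4/6}$, with $z_j=(0,1/j)$. So **local isometric embedding can fail when $K$ vanishes only to second order.** This order is the lowest possible, by [L2].

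A remark after Theorem 1.3 of [K2] asserts that the method there can be modified to cover any Hessian with a positive eigenvalue, and [HK] quotes the result for every nonzero Hessian. Theorem B disproves that extension. It does not conflict with the theorems proved in those papers.

**Corollary C.** *Let $K\ge0$ near $o$. All smooth metrics with the same Taylor series as $g$ at $o$ embed smoothly near $o$ if and only if $K\ge c\operatorname{dist}(\cdot,o)^N$ near $o$ for some $c,N>0$.*

### Ideas of the proofs

For Theorem A we solve a degenerate Dirichlet problem, as Lin did. The only obstruction to smoothness of the solution turns out to be an asymptotic arc on which $K=0$ and $\nabla^2K\ne0$. Such arcs occur for only countably many rotations of the data. The estimate is modelled on the compactness estimates of Kohn and Nirenberg [KN]. The obstruction was suggested by Christ's work on worm domains [C].

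For Theorem B we create a small island of negative curvature. Regularity enters the island from both ends, as in radial point estimates [V]. We prove this with a multiplier of Friedrichs' type [F]. A weak singularity of the metric inside the island must nevertheless radiate along characteristics, which gives a contradiction.

Apart from standard elliptic theory [GT], Friedrichs' mollifier lemma and the classical Darboux equation, the proofs are self-contained.

## 2. The Darboux equation

Write $z=(x,y)$. If $F$ is an isometric immersion and $\mathbf n$ is a fixed unit vector, then $u=\langle F,\mathbf n\rangle$ satisfies
$$\det\nabla^2u=K\det g\,(1-|\nabla u|_g^2).\tag{1}$$
Conversely, if $u$ is a smooth solution with $|\nabla u|_g<1$, then $g-du^2$ is flat. Locally it equals $dF_1^2+dF_2^2$, and $(F_1,F_2,u)$ is a smooth isometric embedding [HH]. So Theorem A follows from the next statement, with $k=K$.

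**Theorem A′.** *Let $k\ge0$ be smooth near $0\in\mathbb R^2$, and let $E(z,\xi)$ be smooth and positive near $(0,0)$. Let $\nabla$ be a smooth torsion-free connection whose curvature tensor is $k$ times a smooth tensor. Then $\det\nabla^2u=kE(z,Du)$ has a smooth solution near $0$ with $\nabla^2u\ge0$ and $|Du|$ as small as we wish.*

With the flat connection, this shows that every smooth $k\geq 0$ is locally the Hessian determinant of a smooth convex function, and the Gauss curvature of a smooth convex graph.

Theorem A′ also covers the degenerate elliptic cases of the Minkowski problems in [CITV], namely spacelike surfaces with $K\le0$ and Lorentzian surfaces with $K\ge0$. There the equation is $\det\nabla^2u=-K\det g\,(1+|\nabla u|_g^2)$.

### The linearized operator

Consider any equation
$$\det H=f(z,Du),\qquad H=\nabla^2u,\qquad H_{ij}=u_{ij}-\Gamma_{ij}^lu_l,$$
in a region where $h:=H_{22}>0$. Put
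$$b=H_{12}/h,\qquad a=f/h^2,\qquad X=\partial_x-b\,\partial_y .$$
Note that $[\partial_y,X]=-b_y\partial_y$. With $Z=(u_x,u_y,u_{xy},u_{yy})$, the equation reads
$$u_{xx}=G(z,Z):=\Gamma_{11}^lu_l+(H_{12}^2+f)/H_{22}.\tag{2}$$
Its linearization is
$$Lv=\nabla^2v(X,X)+a\nabla^2v(\partial_y,\partial_y)-h^{-1}f_{u_l}v_l.\tag{3}$$
Define $p,c,q$ by
$$L=X^2+a\partial_y^2+pX+c\,\partial_y=\partial_x^2-2b\,\partial_x\partial_y+(b^2+a)\partial_y^2+p\,\partial_x+q\,\partial_y .$$
Thus $q=c-pb-Xb$. The next lemma is a form of a known structural fact (compare [H, HK]).

**Lemma 1.** *Suppose $f=k(z)E(z,Du)+f_0(z)$ and the curvature of $\nabla$ is $k$ times a tensor. For a solution $u$,*
$$c=a_y+c_1a+c_2k,$$
*where $c_1,c_2$ are smooth expressions in the data and the 3-jet of $u$.*

*Proof.* Put $Y=\partial_y$, and write $\equiv$ for equality modulo such multiples of $a$ and $k$. We have $H(X,Y)=0$ and $H(X,X)=ah$, so $H(X,\cdot)\equiv0$. By (3), $c$ is congruent to minus the $Y$-component of $\nabla_XX$ in the frame $X,Y$. Differentiating $H(X,Y)=0$ and then using the Ricci identity gives
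$$ch\equiv-H(\nabla_XX,Y)\equiv(\nabla_XH)(Y,X)\equiv(\nabla_YH)(X,X)\equiv Y(ah)\equiv a_yh.\qquad\square$$

**Lemma 2.** *For $s\ge6$, the function $v=\partial_y^su$ satisfies $L_sv=R_s$, where*
$$L_s=(X-sb_y)^2+p(X-sb_y)+a\partial_y^2+(c+sa_y)\partial_y+sc_y+\tbinom s2a_{yy}.$$
*The remainder $R_s$ is a linear combination, with constant coefficients, of*

1. *the terms $p_yX\partial_y^{s-1}u$, $\;b_{yy}X\partial_y^{s-1}u$, $\;p_{yy}\partial_x\partial_y^{s-2}u$, $\;q_{yy}\partial_y^{s-1}u$;*
2. *the terms $(\partial_y^{i_0}\partial_Z^lG)(z,Z)[\partial_y^{i_1}Z,\dots,\partial_y^{i_l}Z]$, with $l\ge0$, $\;i_0+\dots+i_l=s$ and $1\le i_1,\dots,i_l\le s-3$.*

*Proof.* By the chain rule, $\partial_y^s[G(z,Z)]$ is affine in $\partial_y^{s-j}Z$ for $j=0,1,2$, with coefficients $\binom sj\partial_y^j[G_Z(z,Z)]$. The remaining terms are of type 2. Modulo these,
$$\partial_y^s(u_{xx}-G)=Lv+sL'\partial_y^{s-1}u+\tbinom s2L''\partial_y^{s-2}u,$$
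where primes denote $y$-derivatives of the coefficients. Substitute $\partial_x\partial_y^{s-1}u=bv+X\partial_y^{s-1}u$. Modulo terms of type 1,
$$L'\partial_y^{s-1}u=-2b_yXv+a_yv_y+(p_yb+q_y)v,\qquad L''\partial_y^{s-2}u=(2b_y^2+a_{yy})v.$$
Finally, $p_yb+q_y=c_y-pb_y-Xb_y+b_y^2$. Collecting terms gives $L_s$. $\square$

In a term of type 2, every factor except the highest is a derivative of $u$ of order at most $\lfloor s/2\rfloor+2\le\max(6,s-3)$. Since $H^{s-1}\subset C^{s-3}$, we obtain the first of two facts, both valid locally and with bounds.

* **(R)** If $u\in C^6\cap H^{s-1}$ and $X\partial_y^{s-1}u\in L^2$, then $R_s\in L^2$.
* **(N)** If $u\in C^6\cap H^{s-1}$ solves (2) and $\partial_y^su,\ \partial_x\partial_y^{s-1}u\in L^2$, then $u\in H^s$.

For (N), apply $\partial_x^j\partial_y^{s-2-j}$ to (2) for $j=0,1,\dots,s-2$ in turn. The derivatives of order $s$ on the right occur linearly and contain at most $j+1$ derivatives in $x$. The other terms are estimated as in (R).

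The identity $\partial_y^s(u_{xx}-G)=L_sv-R_s$ does not require $u$ to be a solution. By mollification it holds in distributions for $u\in C^6\cap H^s$.

## 3. Proof of Theorem A′

### Step 1. Two linear inequalities

Let $\Omega=[-1,1]\times(\mathbb R/8\mathbb Z)$, and let $\|\cdot\|$ be the norm of $L^2(\Omega)$.

**Lemma 3.** *Let $P=X^2+a\partial_y^2+pX+c\partial_y+d$ have smooth coefficients on $\Omega$, with $a\ge0$ and $|b_y|,|p|\le1/12$. If $v$ is smooth and vanishes on $\partial\Omega$, then $\|v\|\le3\|Xv\|$ and*
$$\tfrac12\|Xv\|^2+\int av_y^2\le-\int vPv+\int\left(\tfrac12a_{yy}-\tfrac12c_y+d\right)v^2.\tag{4}$$
*If also $|a_{yy}|+|c_y|+|d|\le1/36$, then $\|v\|\le36\|Pv\|$.*

*Proof.* We have $\int X\phi=\int b_y\phi$ whenever $\phi$ vanishes on $\partial\Omega$. Taking $\phi=xv^2$ gives $\|v\|\le3\|Xv\|$. Taking $\phi=vXv$ gives
$$-\int v(X^2+pX)v=\|Xv\|^2-\int(b_y+p)\,vXv\ge\tfrac12\|Xv\|^2 .$$
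Integrating the other terms by parts in $y$ yields (4). The last claim follows from the first two. $\square$

For $w$ vanishing on $\partial\Omega$ and $N\ge2$, we also have
$$\|w\|_{H^N}\le C\big(\|w_{xx}\|_{H^{N-2}}+\|\partial_y^Nw\|\big).\tag{5}$$
This follows from Poincaré's inequality in $x$ and the identity $\|\partial_x\partial_y^{N-1}w\|^2=\int\partial_x^2\partial_y^{N-2}w\;\partial_y^Nw$.

### Step 2. A family of elliptic problems

Let $O_\theta$ be the rotation by $\theta\in[0,1]$. Pull the equation back by $z\mapsto\delta^2O_\theta z$ and divide the unknown by $\delta^3$. The equation keeps its form, with the pulled-back connection $\Gamma^\theta$ and
$$k^\theta(z)=\delta^2k(\delta^2O_\theta z),\qquad E^\theta(z,\xi)=E(\delta^2O_\theta z,\delta O_\theta\xi).$$
On bounded sets, $\Gamma^\theta$ and $k^\theta E^\theta$ are $O(\delta^2)$, as is each of their derivatives in $z,\xi,\theta$.

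Represent $\mathbb R/8\mathbb Z$ by $|y|\le4$. Choose smooth periodic functions $\chi(y),\eta(y)\ge0$ such that $\chi=1$ for $|y|\le2$, $\chi=0$ for $|y|\ge3$, and $\eta$ vanishes exactly for $|y|\le1$. For $0<\varepsilon\le\delta$ and $0\le\tau\le1$, consider
$$\det\big(u_{ij}-\tau\chi\,(\Gamma^\theta)^l_{ij}u_l\big)=\tau\chi k^\theta E^\theta(z,Du)+\tau\delta\eta+\varepsilon,\qquad u=\tfrac12y^2+w,\quad w|_{\partial\Omega}=0.\tag{6}$$
This is a well-defined equation for $w$ on $\Omega$, and it is elliptic when $w$ is small in $C^2$. In the form (2) it reads
$$w_{xx}=\frac{w_{xy}^2}{1+w_{yy}}+O(\delta).\tag{7}$$
The last term is a smooth function of $(z,\theta,Dw,w_{xy},w_{yy})$, and each of its derivatives is $O(\delta)$. Lemma 2 applies to (7) with $w$ in place of $u$. In this step, constants are independent of $\delta,\varepsilon,\tau,\theta$.

**An a priori bound.** Let $w$ be a smooth solution with $r=\|w\|_{H^8}\le r_0$, where $r_0$ and $\delta$ are small. Then $a,b,p,q$ are $O(\delta+r)$ in $C^4$.

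Moreover $\|R_8\|\le C(\delta+r^2)$. Indeed, the terms of type 1 are $O((\delta+r)r)$. A term of type 2 either has a coefficient $O(\delta)$, or comes from $w_{xy}^2/(1+w_{yy})$ and so has $l\ge2$.

Lemma 3 applied to $L_8$ now gives $\|\partial_y^8w\|\le C(\delta+r^2)$. By (7), $\|w_{xx}\|_{H^6}$ obeys the same bound. So (5) gives $r\le C(\delta+r^2)$. Fixing first $r_0$ and then $\delta$ small, we conclude that
$$\|w\|_{H^8}\le r_0\quad\Longrightarrow\quad\|w\|_{H^8}\le C\delta\le r_0/2.\tag{8}$$

**Existence and uniqueness.** Consider the set of $\tau$ for which (6) has a smooth solution with $\|w\|_{H^8}<r_0$.

* It contains $0$, with $w=\varepsilon(x^2-1)/2$.
* It is open, by the implicit function theorem in $C^{8,1/2}$, because $L$ is uniformly elliptic and has no zeroth-order term.
* It is closed, by (8), the compact inclusion $H^8\subset C^6$, and Schauder regularity.

Hence there is a solution $w_{\varepsilon,\theta}$ for $\tau=1$. By the maximum principle it is unique in the ball $\|w\|_{H^8}<r_0$. It therefore depends smoothly on $\theta$.

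**Dependence on $\theta$.** The derivative $\dot w=\partial_\theta w_{\varepsilon,\theta}$ vanishes on $\partial\Omega$, and $\|L\dot w\|_{H^4}\le C\delta$. Since $a,b,p,q$ are $O(\delta)$ in $C^4$,
$$\big\|(L-8b_yX+4a_y\partial_y)\,\partial_y^4\dot w\big\|+\|\dot w_{xx}\|_{H^2}\le C\delta\,(1+\|\dot w\|_{H^4}).$$
For small $\delta$, Lemma 3 and (5) give $\|\dot w\|_{C^2}\le C\|\dot w\|_{H^4}\le C\delta$. Consequently
$$|b|+|Db|+|\partial_\theta b|\le C\delta.\tag{9}$$

We now fix a small $\delta$. **It will not be decreased as the order of differentiation grows.**

By Arzelà–Ascoli there are $\varepsilon_n\to0$ such that $w_{\varepsilon_n,\theta}\to w_\theta$ in $C^2$, uniformly in $\theta$. By (8) the convergence also holds in $C^6$. On the square $[-1,1]^2$, the function $\frac12y^2+w_\theta$ solves the rescaled equation, and $h>0$. It remains to find one $\theta$ for which $w_\theta$ is smooth.

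### Step 3. Choice of $\theta$

Let $b_\theta$ and $X_\theta$ belong to $w_\theta$. Transfer $X_\theta$ from $[-1,1]^2$ back to the original plane. At a point $z$ its direction has angle
$$\theta-\arctan b_\theta(\delta^{-2}O_\theta^{-1}z).$$
By (9), the second term is Lipschitz in $\theta$ with constant $O(\delta)$. So at any given point, different values of $\theta$ give different lines.

Let $S=\{k=0,\ D^2k\ne0\}$. Call $\theta$ *exceptional* if the transferred field has a nontrivial integral arc contained in $S$.

**Only countably many $\theta$ are exceptional.** Since $k\ge0$, we have $Dk=0$ on $S$. Near each of its points, $S$ therefore lies in a regular curve, either $\{k_x=0\}$ or $\{k_y=0\}$. Cover $S$ by countably many such neighbourhoods, and choose a countable dense subset of each corresponding curve. An integral arc in $S$ contains an open piece of one of these curves. It is thus tangent to that curve at one of the chosen points. Each pair consisting of a curve and a chosen point accounts for at most one $\theta$.

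Fix a nonexceptional $\theta$. With the coefficients belonging to $w_\theta$, define the continuous function
$$\mu=|a|+|a_y|+|a_{yy}|+|c|+|c_y|.$$
We claim:
$$\text{if $a=0$ on a nontrivial integral arc of $X$ in $\Omega$, then $\mu=0$ on that arc.}\tag{10}$$
On such an arc $\eta=0$. Hence $|y|\le1$, $\chi=1$ nearby, and $k^\theta=0$. Also $D^2k^\theta=0$ on the arc, since otherwise a subarc would lie in $S$. All derivatives of $\eta$ vanish for $|y|\le1$. Thus $a=(k^\theta E^\theta+\delta\eta)/h^2$ vanishes on the arc together with its first and second derivatives. Lemma 1 then gives $c=c_y=0$ there. This proves (10).

### Step 4. Bounds for all derivatives

Write $w_n=w_{\varepsilon_n,\theta}$, and let $a_n,X_n,\mu_n$ be the corresponding objects. They converge uniformly to $a,X,\mu$. We prove by induction on $s$ that
$$\sup_n\big(\|w_n\|_{H^s}+\|X_n\partial_y^sw_n\|\big)<\infty.\tag{11}$$
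This holds for $s=7$ by (8). Let $s\ge8$ and assume it for $s-1$. Constants may now depend on $s$, but not on $n$. By (R), $R_s$ is bounded in $L^2$.

**Removing $s$ from the $X$-terms.** We drop the index $n$ in this paragraph. Solve $X\psi=b_y$ with $\psi=0$ on $x=0$. Then $\psi$ is bounded in $C^2$, and $(X-sb_y)e^{s\psi}=e^{s\psi}X$ as operators. By Lemma 2, $V=e^{-s\psi}\partial_y^sw$ satisfies
$$(X^2+pX+a\partial_y^2+\hat c\,\partial_y+\hat d)V=e^{-s\psi}R_s,$$
where
$$\hat c=c+sa_y+2sa\psi_y,\qquad \hat d=sc_y+\tbinom s2a_{yy}+s(c+sa_y)\psi_y+a(s\psi_{yy}+s^2\psi_y^2).$$
The coefficient $p$ is unchanged, so (4) applies for every $s$. Also $|\hat c_y|+|\hat d|\le C\mu$.

Put $N_n^2=\|X_nV_n\|^2+\int a_n(\partial_yV_n)^2$. Then Lemma 3 gives
$$N_n^2\le CN_n+C\int\mu_nV_n^2.\tag{12}$$
Suppose that $N_n\to\infty$ along a subsequence, and put $U_n=V_n/N_n$. We shall show that $\int\mu_nU_n^2\to0$, which contradicts (12).

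**The elliptic region.** We have $\|U_n\|\le3$, and $\partial_yU_n$ is bounded in $L^2$ on compact subsets of $\{a>0\}$. Moreover $e^{s\psi_n}U_n=\partial_y\phi_n$, where $\phi_n=\partial_y^{s-1}w_n/N_n\to0$ in $L^2$. For a cutoff $\zeta$ supported in $\{a>0\}$, it follows that
$$\int\zeta^2(\partial_y\phi_n)^2=-\int\phi_n\,\partial_y(\zeta^2e^{s\psi_n}U_n)\to0 .$$
So $U_n\to0$ in $L^2$ on compact subsets of $\{a>0\}$.

**Transport along $X$.** Let $x\mapsto\Phi_n(x,t)$ be the integral curve of $X_n$ through $(0,t)$. The maps $\Phi_n$ are diffeomorphisms of $\Omega$ with Jacobians in $[\frac12,2]$. They converge uniformly to the corresponding map $\Phi$ for $X$. The functions $W_n=U_n\circ\Phi_n$ satisfy $\|W_n\|^2\le18$ and $\|\partial_xW_n\|^2\le2$.

Divide $[-1,1]$ into closed intervals $I$ of equal length $\rho$. For each $I$, define the compact set
$$T_I=\{t:\ \max_{x\in I}\mu(\Phi(x,t))\ge\rho\}.$$
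Let $t\in T_I$. By (10), $a\circ\Phi>0$ on some closed rectangle $I'\times I''$, where $I'\subset I$ has positive length and $t$ is interior to $I''$. On this rectangle $W_n\to0$ in $L^2$. Finitely many such intervals $I''$ cover $T_I$. Partition $T_I$ accordingly, and average the inequality
$$W_n(x,t)^2\le2W_n(x',t)^2+2\rho\int_I(\partial_xW_n)^2\,dx$$
over $x'\in I'$. Integrating in $(x,t)$ gives
$$\int_{I\times T_I}W_n^2\le2\rho^2\int_{I\times T_I}(\partial_xW_n)^2+o(1).$$
Outside the sets $I\times T_I$ we have $\mu\circ\Phi<\rho$. Summing over $I$, we obtain
$$\limsup_n\int\mu_nU_n^2\le2\big(18\rho+4\rho^2\max\mu\big).$$
Since $\rho$ can be arbitrarily small, this gives the contradiction.

Thus $N_n$ is bounded, and so $\partial_y^sw_n$ and $X_n\partial_y^sw_n$ are bounded in $L^2$. So is $\partial_x\partial_y^{s-1}w_n=X_n\partial_y^{s-1}w_n+b_n\partial_y^sw_n$. Now (N) gives (11).

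Therefore $w_\theta$ is smooth. The corresponding solution of the original equation has gradient $O(\delta)$. Its Hessian is semidefinite because $h>0$ and $\det H\ge0$. This proves Theorems A′ and A. $\blacksquare$

## 4. Regularity inside a hyperbolic island

This section is linear. Let $Q$ be a closed square with sides parallel to the axes. Let $a,b,t\in C^4(Q)$ and $X=\partial_x-b\partial_y$, with $Xt=0$ and $t_y>0$. Fix a number $t_0$, and put
$$Q_+=\{t>t_0\}\cap\operatorname{int}Q,\qquad A=\max_Q|a_y|.$$
Assume:

* **(H1)** $\{a\le0\}\subset\operatorname{int}Q$, and $t\le t_0$ on the bottom edge of $Q$.
* **(H2)** $a_y>A/3$ at each point of $Q_+$ where $a=Xa=0$.

**Lemma 4.** *Let $P=X^2+a\partial_y^2+pX+(\kappa a_y+c_0a)\partial_y$, with $p,c_0\in C^1(Q)$ and a constant $\kappa\ge7$. Suppose that on $Q_+$*
$$v,\ Pv\in L^2_{\rm loc},\qquad v_x\in L^2_{\rm loc}+\partial_yL^2_{\rm loc},$$
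*and that $v\in H^1_{\rm loc}(Q_+\cap\{a>0\})$. Then $v\in H^1_{\rm loc}(Q_+)$.*

*Proof.* Multiply $v$ by a cutoff supported in $\operatorname{int}Q$ and equal to $1$ near $\{a\le0\}$. This preserves the hypotheses, so we may assume that $v$ vanishes near $\partial Q$.

Fix $t_1>t_0$. For large $\lambda$ put
$$\varphi=e^{\lambda t}(t-t_1)_+^4,\qquad \|f\|_\varphi^2=\int\varphi f^2.$$
Then $\varphi\in C^3$, $X\varphi=0$, $\varphi_y\ge\lambda t_y\varphi$, and $\varphi_y^2\le C_\lambda\varphi$. Below, $C$ is independent of $\lambda$ and of $\varepsilon\in(0,1]$. The constant $C_\lambda$ may depend on $\lambda$ and $v$, but not on $\varepsilon$.

**Regularization.** Extend functions by zero above $Q$, and set
$$Jf(x,y)=\frac1\varepsilon\int_0^\infty e^{-\tau/\varepsilon}f(x,y+\tau)\,d\tau .$$
Thus $J=(1-\varepsilon\partial_y)^{-1}$ and $\varepsilon J\partial_y=J-1$. Because $\varphi$ is nondecreasing in $y$, we have $\|Jf\|_\varphi\le\|f\|_\varphi$.

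The function $V=Jv$ belongs to $H^1_{\rm loc}(Q_+)$ and vanishes near the top and the vertical sides of $Q$. It tends to $v$ in $L^2(\{t\ge t_1\})$ as $\varepsilon\to0$. For some bounded functions $\ell_1,\ell_2$,
$$[\partial_y,P]V=\partial_y(a_yV_y-2b_yXV)+\ell_1XV+\ell_2V_y .$$
Applying $P$ to $v=V-\varepsilon V_y$ therefore gives
$$PV=JPv+(1-J)(a_yV_y-2b_yXV)-J\big(\varepsilon\ell_1XV+\ell_2(V-v)\big).$$
Hence $PV\in L^2_{\rm loc}$, and
$$\|PV\|_\varphi\le2A\|V_y\|_\varphi+C\|XV\|_\varphi+C_\lambda.\tag{13}$$

**The multiplier.** By (H2) and compactness, we can choose $\Lambda>0$ such that
$$(\kappa-\tfrac12)a_y+\tfrac12\Lambda(Xa)^2>2A\quad\text{on }\{a=0,\ t\ge t_1\}.\tag{14}$$
Choose $\beta>4\Lambda^2\max(Xa)^2$, and define
$$\alpha=\frac{\Lambda\,Xa}{(1+\beta^2a^2)^{1/4}},\qquad\omega=\frac{\beta a}{4(1+\beta^2a^2)^{1/2}}.$$
Then $|\omega|\le\frac14$ and $\alpha^2a^2\le a\omega$. Also $a\omega>0$ wherever $a\ne0$.

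Let $\mathcal E$ denote any quantity bounded by $C\int\varphi\,(|XV|^2+|XV||V_y|+|a|V_y^2)$. Integration by parts, using $X\varphi=0$ and $[\partial_y,X]=-b_y\partial_y$, gives
$$\begin{aligned}
\int\varphi V_y\,PV&=\int\tfrac12\varphi_y\big((XV)^2-aV_y^2\big)+\int(\kappa-\tfrac12)\varphi a_yV_y^2+\mathcal E,\\
\int\varphi\alpha\,XV\,PV&=-\int\varphi_y\,\alpha a\,V_yXV+\int\tfrac12\varphi\,\alpha(Xa)V_y^2+\mathcal E,\\
-\int\varphi_y(\tfrac12+\omega)V\,PV&=\int\varphi_y(\tfrac12+\omega)\big((XV)^2+aV_y^2\big)+O(C_\lambda).
\end{aligned}$$
In the third line, the terms containing $VXV$ or $VV_y$ have $C^1$ coefficients and are integrated by parts once more. All three identities hold for $V\in H^1$ with $PV\in L^2$, by Friedrichs' lemma.

Add the three identities, and put $MV=\varphi V_y+\varphi\alpha XV-\varphi_y(\frac12+\omega)V$. The total coefficient of $\varphi_y$ on the right is
$$(1+\omega)(XV)^2-\alpha a\,V_yXV+a\omega V_y^2\ \ge\ \tfrac14(XV)^2+\tfrac12a\omega V_y^2 .$$
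The resulting coefficient of $\varphi V_y^2$ is at least
$$\tfrac12\lambda t_y\,a\omega+(\kappa-\tfrac12)a_y+\tfrac12\alpha Xa-C|a|.$$
There is $\nu>0$ such that this exceeds $2A+\nu$ on $\{t\ge t_1\}$ for all large $\lambda$. Near $\{a=0\}$ this follows from (14), and elsewhere the first term dominates. So, with $\nu'>0$ independent of $\lambda$,
$$\int MV\,PV\ge\nu'\lambda\|XV\|_\varphi^2+(2A+\nu)\|V_y\|_\varphi^2-C\|XV\|_\varphi\|V_y\|_\varphi-C_\lambda .$$
On the other hand,
$$\int MV\,PV\le\|PV\|_\varphi\big(\|V_y\|_\varphi+C\|XV\|_\varphi+C_\lambda\big).$$
Combining these with (13) gives
$$(\nu'\lambda-C)\|XV\|_\varphi^2+\nu\|V_y\|_\varphi^2\le C\|XV\|_\varphi\|V_y\|_\varphi+C_\lambda\big(1+\|XV\|_\varphi+\|V_y\|_\varphi\big).$$
For a fixed large $\lambda$, this bounds $\|XV\|_\varphi$ and $\|V_y\|_\varphi$ uniformly in $\varepsilon$. Hence $v\in H^1_{\rm loc}(\{t>t_1\})$. Since $t_1>t_0$ was arbitrary, the lemma follows. $\square$

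## 5. Proof of Theorem B

Use isothermal coordinates, so that $g=e^{2\sigma_0}|dz|^2$, and put $k=-\Delta\sigma_0=e^{2\sigma_0}K$. For the metric $e^{2\sigma}g$, equation (1) becomes
$$\det\nabla^2u=(k-\Delta\sigma)E,\qquad E=e^{2\sigma_0+2\sigma}-|Du|^2.\tag{15}$$
The Christoffel symbols depend on $\sigma$ only through $D\sigma$.

**Proposition 5.** *Let $B$ be a closed disc at whose centre $k=0$, $Dk=0$ and $D^2k>0$. For every $n$ there is $\sigma\in C_c^\infty(\operatorname{int}B)$ with $\|\sigma\|_{C^n}<2^{-n}$ such that $e^{2\sigma}g$ has no isometric immersion $F:B\to\mathbb R^3$ with $\|F\|_{C^7(B)}\le n$.*

*Proof.* Suppose this fails for some $n$. Take the centre of $B$ as origin.

**Step 1. An island containing a weak singularity.** Fix an even integer $m\ge\max(n,10)$, and put $\gamma=\frac14$. Choose $\chi\in C_c^\infty(\operatorname{int}B)$ equal to $1$ near $0$, and set
$$\sigma_r=r^2\chi\left(\frac{|z|^2}4+\frac{|z|^{m+1+\gamma}}{(m+1+\gamma)^2}\right).$$
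Then $\sigma_r\in C^{m+1}$ is smooth away from $0$. Near $0$,
$$\Delta\sigma_r=r^2+r^2|z|^{m-1+\gamma}.$$

For small $r$, our supposition applies to the mollifications of $\sigma_r$. By Arzelà–Ascoli, $e^{2\sigma_r}g$ has an isometric immersion $F_r$, bounded in $C^{6,1}$ uniformly in $r$. Along a sequence $r\to0$, the $F_r$ converge in $C^6$ to an isometric immersion $F_0$ of $g$.

Let $\mathbf n$ be a unit normal of $F_0$ at $0$, and put $u_r=\langle F_r,\mathbf n\rangle$. Then $Du_0(0)=0$ and $\det D^2u_0(0)=0$.

We claim that $D^2u_0(0)\ne0$. Otherwise, by (15), the cubic Taylor term $T$ of $u_0$ would satisfy $\det D^2T>0$ for $z\ne0$. The linear function $T_{xx}$ would then have no zero in $\mathbb R^2\setminus\{0\}$, which is impossible.

So $D^2u_0(0)$ has rank one. Choose new linear coordinates $(x,y)$, and the sign of $\mathbf n$, so that
$$k=x^2+y^2+O(|z|^3),\qquad D^2u_0(0)=\operatorname{diag}(0,h_0),\quad h_0>0 .$$
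This multiplies $E$ by a positive constant. The symbols $|z|$ and $\Delta$ keep their old meanings.

Form $h,a,b,X$ for $u_r$. On $[-3r,3r]^2$, as $r\to0$, we have uniformly $b\to0$ and $E/h^2\to e_0$ for a constant $e_0>0$. The first derivatives of these functions stay bounded. Hence
$$r^{-2}a(rx,ry)\to e_0(x^2+y^2-1)\quad\text{in }C^1([-2,2]^2).$$

Let $Q=[-2r,2r]^2$, and solve $Xt=0$ with $t(0,y)=y$. Then $t\in C^4(Q)$, $t_y>0$ and $t=y+o(r)$. The points where $a=Xa=0$ lie within $o(r)$ of $(0,\pm r)$. At these points $a_y=(\pm2e_0+o(1))r$, whereas $A=(4e_0+o(1))r$.

Thus, for small $r$, (H1) and (H2) hold both for $t_0=-r/2$ and for $t_0=0$. They also hold after the reflection $(y,t)\mapsto(-y,-t)$. Fix such an $r$, and write $u=u_r$, $\sigma=\sigma_r$.

**Step 2. The solution is smooth away from the curve $t=0$.** The origin lies in $\{a<0\}$. So $u$ is smooth in $\{a>0\}$, by elliptic regularity.

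The function $G$ in (2) is a smooth function of $z$, $Z$ and $(\sigma,D\sigma,\Delta\sigma)$. The last triple belongs to $C^{m-1}\cap H^m$. Hence Lemma 2 and (R) remain valid for $s\le m$, and (N) remains valid for $s\le m+1$. Away from the origin they hold for all $s$.

Since $k-\Delta\sigma=ah^2/E$, Lemma 1 gives $c=a_y+c_0a$ with $c_0\in C^3$. Let $P_s$ be $L_s$ with its zeroth-order term removed:
$$P_s=X^2+a\partial_y^2+(p-2sb_y)X+\big((s+1)a_y+c_0a\big)\partial_y .$$
For $s\ge6$ this is an operator of the form in Lemma 4.

Suppose that $u\in H^s_{\rm loc}(Q_+)$ with $s\ge6$, and that either $s\le m$ or $0\notin Q_+$. Then $v=\partial_y^su$ satisfies
$$v\in L^2_{\rm loc},\qquad v_x=\partial_y(\partial_x\partial_y^{s-1}u)\in\partial_yL^2_{\rm loc},\qquad P_sv\in L^2_{\rm loc}.$$
Lemma 4 gives $v\in H^1_{\rm loc}(Q_+)$, and then (N) gives $u\in H^{s+1}_{\rm loc}(Q_+)$.

Start from $u\in C^6$. Run this induction with $t_0=-r/2$, with $t_0=0$, and after reflection. We obtain
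$$u\in H^{m+1}\text{ near }0,\qquad u\in C^\infty\text{ in }\{t\ne0\}\cap\operatorname{int}Q.\tag{16}$$

**Step 3. Integration along a characteristic.** Work near $0$. Put
$$v=\partial_y^mu\in H^1,\qquad \Psi=\partial_y^m|z|^{m-1+\gamma}.$$
The function $\Psi$ is homogeneous of degree $\gamma-1$.

Apply Lemma 2 with $s=m$. By (16), the derivatives of $u$ of order at most $m$ lie in $H^1$, and those of order at most $m-2$ lie in $C^1$. Among the derivatives of $(\sigma,D\sigma,\Delta\sigma)$ that occur, only $\partial_y^m\Delta\sigma=r^2\Psi$ can fail to lie in $H^1$. In every product, all factors but one are $C^1$. Therefore
$$P_mv=-r^2(E/h)\,\Psi+R,\qquad R\in H^1 .$$

Since $a(0)<0$, there are $C^4$ characteristic coordinates $(\xi,\tau)$ centred at $0$, given by first integrals of $X\pm\sqrt{-a}\,\partial_y$. In these coordinates $P_m$ is a nonvanishing $C^3$ multiple of $\partial_\xi\partial_\tau+B_1\partial_\xi+B_2\partial_\tau$, with $B_1,B_2\in C^2$. Put $\rho=\exp\int_0^\xi B_2\,d\xi$. The equation becomes
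$$\partial_\xi(\rho v_\tau+\rho B_1v)=\vartheta\,\Psi+R',$$
where $R'\in H^1$, $\vartheta\in C^1$ and $\vartheta(0)\ne0$.

The characteristic $\tau=0$ crosses the curve $t=0$ transversally at the origin. Choose a cutoff $\zeta(\xi)$ with small support, equal to $1$ near $0$. By (16), $v$ is $C^4$ in these coordinates near $\operatorname{supp}\zeta'\times\{0\}$. It follows that
$$I(\tau):=\int\zeta\vartheta\Psi\,d\xi=-\int\zeta'\,(\rho v_\tau+\rho B_1v)\,d\xi-\int\zeta R'\,d\xi$$
belongs to $H^1$ near $\tau=0$. It is continuous, because $|\Psi|\le C|\xi|^{\gamma-1}$. Hence
$$I(\tau)-I(0)=O(|\tau|^{1/2}).\tag{17}$$

**Step 4. The singularity contradicts (17).** Let $\mathbf e_1,\mathbf e_2$ be the vectors $\partial_\xi,\partial_\tau$ at the origin. For $\tau>0$, substitute $\xi\mapsto\tau\xi$ in the integral $\tau^{-\gamma}(I(\tau)-I(0))$. By the homogeneity of $\Psi$ and the mean value theorem, the new integrand is bounded by the integrable function $C\min(|\xi|^{\gamma-1},|\xi|^{\gamma-2})$. Dominated convergence gives
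$$\lim_{\tau\downarrow0}\frac{I(\tau)-I(0)}{\tau^\gamma}=\vartheta(0)\,\mathcal R(\Psi),\qquad \mathcal R(\Psi):=\int_{\mathbb R}\big[\Psi(\xi\mathbf e_1+\mathbf e_2)-\Psi(\xi\mathbf e_1)\big]\,d\xi .$$

We show that $\mathcal R(\Psi)\neq0$. By the fundamental theorem of calculus, $\mathcal R(\partial_{\mathbf e_1}\Psi_1)=0$ whenever $\Psi_1$ is homogeneous of degree $\gamma$ and smooth away from $0$.

Modulo multiples of $\partial_{\mathbf e_1}$, both $\partial_y^m$ and $\Delta^{m/2}$ are nonzero constant multiples of $\partial_{\mathbf e_2}^m$. This is because $\partial_y$ is not parallel to $\mathbf e_1$ and $\Delta$ is elliptic. Moreover $\Delta^{m/2}|z|^{m-1+\gamma}$ is a positive multiple of $|z|^{\gamma-1}$. So $\mathcal R(\Psi)$ is a nonzero multiple of $\mathcal R(|z|^{\gamma-1})$.

Adding a multiple of $\mathbf e_1$ to $\mathbf e_2$ does not change $\mathcal R$, so we may take $\mathbf e_2\perp\mathbf e_1$. The integrand of $\mathcal R(|z|^{\gamma-1})$ is then strictly negative.

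Thus the limit above is nonzero. Since $\gamma=\frac14<\frac12$, this contradicts (17). $\square$

**Proof of Theorem B.** Take $o=0$. The hypothesis holds equally for $k$ and its Euclidean derivatives. Enlarge the $\epsilon_j$ so that they are positive, still decay faster than every power of $|z_j|$, and satisfy $D^2k(z_j)\ge-\epsilon_j\,\mathrm{Id}$. Pass to a subsequence so that the closed discs $B_j$ with centre $z_j$ and radius $|z_j|/4$ are disjoint.

Choose quartic polynomials $\pi_j$ in $z-z_j$, with coefficients $O(|z_j|^N)$ for every $N$, such that
$$\Delta\pi_j=k(z_j)+Dk(z_j)\cdot(z-z_j)-\epsilon_j|z-z_j|^2 .$$
Let $\chi_j\in C_c^\infty(\operatorname{int}B_j)$ be rescaled copies of one cutoff, equal to $1$ near $z_j$. Then $\pi=\sum\chi_j\pi_j$ is smooth and vanishes to infinite order at $0$. The metric $e^{2\pi}g$ satisfies the hypothesis of Proposition 5 on every $B_j$.

Let $\sigma^{(j)}$ be given by Proposition 5 on $B_j$ with $n=j$. The series $\sigma=\sum\sigma^{(j)}$ converges in $C^\infty$, and its sum vanishes to infinite order at $0$. So $\tilde g=e^{2\pi+2\sigma}g$ has the same Taylor series as $g$.

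A $C^7$ isometric immersion of $\tilde g$ near $0$ would have $C^7(B_j)$-norm at most $j$ for large $j$. This contradicts the choice of $\sigma^{(j)}$. $\blacksquare$

**Proof of Corollary C.** If $K\ge c|z|^N$, then every metric with the same Taylor series has nonnegative curvature near $0$, and Theorem A applies.

Otherwise there are $z_j\to0$, $z_j\ne0$, with $0\le K(z_j)<|z_j|^j$. Taylor's formula for a smooth nonnegative function gives $|DK|\le CK^{1/2}$ and $D^2K\ge-CK^{1/3}\,\mathrm{Id}$ near $0$. So Theorem B applies. $\blacksquare$

**Remark.** The proof of Theorem B also works with $\Gamma=0$ and $E=1$, with the bound imposed on $u$ in place of $F$. It gives a smooth function $k$, with Taylor series exactly $x^2$, for which $\det D^2u=k$ has no $C^7$ solution near the origin. The exponent $7$ is not claimed to be optimal in either statement.

## References

[C] M. Christ, Global $C^\infty$ irregularity of the $\bar\partial$-Neumann problem for worm domains, *J. Amer. Math. Soc.* 9 (1996).

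[CITV] J. Clelland, T. Ivey, N. Tehseen, P. Vassiliou, Isometric embedding and Darboux integrability, arXiv:1801.00241.

[F] K. O. Friedrichs, Symmetric positive linear differential equations, *Comm. Pure Appl. Math.* 11 (1958).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 1983.

[H] Q. Han, Local isometric embedding of surfaces with Gauss curvature changing sign stably across a curve, *Calc. Var. PDE* 25 (2006).

[HH] Q. Han, J.-X. Hong, *Isometric Embedding of Riemannian Manifolds in Euclidean Spaces*, AMS, 2006.

[HHL] Q. Han, J.-X. Hong, C.-S. Lin, Local isometric embedding of surfaces with nonpositive Gaussian curvature, *J. Differential Geom.* 63 (2003).

[HK] Q. Han, M. Khuri, On the local isometric embedding in $\mathbb R^3$ of surfaces with Gaussian curvature of mixed sign, *Comm. Anal. Geom.* 18 (2010).

[HZ] J.-X. Hong, C. Zuily, Existence of $C^\infty$ local solutions for the Monge–Ampère equation, *Invent. Math.* 89 (1987).

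[K1] M. Khuri, The local isometric embedding in $\mathbb R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign to finite order on a curve, *J. Differential Geom.* 76 (2007).

[K2] M. Khuri, Local solvability of a class of degenerate Monge–Ampère equations and applications to geometry, arXiv:1003.2243.

[K3] M. Khuri, Counterexamples to the local solvability of Monge–Ampère equations in the plane, arXiv:1003.2241.

[KN] J. J. Kohn, L. Nirenberg, Non-coercive boundary value problems, *Comm. Pure Appl. Math.* 18 (1965).

[L1] C.-S. Lin, The local isometric embedding in $\mathbb R^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature, *J. Differential Geom.* 21 (1985).

[L2] C.-S. Lin, The local isometric embedding in $\mathbb R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly, *Comm. Pure Appl. Math.* 39 (1986).

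[Li] T.-Y. Lin, On the local isometric embedding in $\mathbb R^3$ of surfaces with zero sets of Gaussian curvature forming cusp domains, arXiv:1510.07505.

[Lo] Z. Long, Smooth local isometric embeddings in dimension four, arXiv:2611.10598.

[NY] N. Nadirashvili, Y. Yuan, Counterexamples for local isometric embedding, arXiv:math/0208127.

[P] A. V. Pogorelov, An example of a two-dimensional Riemannian metric admitting no local realization in $E_3$, *Soviet Math. Dokl.* 12 (1971).

[V] A. Vasy, Microlocal analysis of asymptotically hyperbolic and Kerr–de Sitter spaces, *Invent. Math.* 194 (2013).

[Y] S.-T. Yau, Problem section, in *Seminar on Differential Geometry*, Ann. of Math. Studies 102, 1982.
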